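\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\tid}{\mathbf{1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\rev}{\mathrm{rev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}[section]
\newtheorem{PROP}[THM]{Proposition}
\newtheorem{LEMMA}[THM]{Lemma}
\newtheorem{COR}[THM]{Corollary}
\theoremstyle{definition}
\newtheorem{REM}[THM]{Remark}
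\newtheorem{DEF}[THM]{Definition}

\title{An odd order theorem for fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complex fusion category whose Frobenius--Perron dimension is an odd integer is solvable. In particular, a modular tensor category whose charge-conjugation invariant has trace one is obtained from a pointed category by gauging cyclic groups, and every semisimple Hopf algebra of odd dimension greater than one has a non-trivial group-like element. The main step is to show that conformal blocks in odd dimension are unitary. We deduce this from a $2$-adic congruence between their Hodge numbers, which comes from tubes carrying a rotational symmetry.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to extend the odd order theorem of Feit and Thompson~\cite{FT} from finite groups to fusion categories. Following Etingof, Nikshych and Ostrik~\cite{ENO11}, a fusion category is \emph{solvable} if it can be built from $\Vect$ by finitely many extensions and equivariantisations by cyclic groups of prime order. The category $\Rep(G)$ is solvable exactly when $G$ is. Our main result, Theorem~\ref{thm:main}, states that
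\begin{center}
\emph{every fusion category of odd integer Frobenius--Perron dimension is solvable.}
\end{center}
This statement is conjectured in~\cite{CP}. It answers, in odd dimension, the question of whether every weakly integral fusion category is weakly group-theoretical~\cite[Section~11]{ENO11}. Earlier results cover dimensions with at most two prime factors~\cite[Theorem~1.6]{ENO11}, braided categories in which the dimensions of the simple objects are powers of one prime~\cite{NP}, and modular categories of small rank~\cite{BR,CP}.

To see what the theorem means for conformal field theory, let $\C$ be a modular tensor category. King and Hardiman~\cite{KH} show that the NIM-rep of a pivotal module category has multiplicities $Z_{I,I^{\vee}}$, where $Z$ is its modular invariant. The number of boundary conditions is therefore $\sum_I Z_{I,I^{\vee}}$. When $Z$ is the identity matrix, this sum is the trace of the charge-conjugation matrix $C$, and it takes its least possible value, $1$, exactly when $\C$ has odd dimension~\cite{HR,NS07}. Examples are $\mathrm{SU}(3)$ at level one and the Drinfeld double of the non-abelian group of order $21$. The first is pointed, and the second is a cyclic orbifold of a pointed category. Corollary~\ref{cor:modular} shows that every example is an iterated cyclic orbifold of a pointed category. Even the existence of one non-trivial simple current was an open problem~\cite{CP}.

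Standard reductions show that a minimal modular counterexample would be non-pointed and \emph{simple}, i.e.\ without fusion subcategories other than $\Vect$ and itself. We exclude this by studying its braid group representations, in three steps.

The first step, and the only one that uses oddness directly, shows that these representations are unitary (Theorem~\ref{thm:unitary}). Godfard~\cite{God1,God2} has shown that conformal blocks always carry Hodge structures. As in his work and that of Deroin and Eyssidieux~\cite{DE}, the Hodge numbers deform the fusion algebra. The argument of~\cite{KH} compares an action of the fusion algebra drawn on a tube with an action by integer matrices. We make a comparison in the same spirit for tubes with a rotational symmetry, which give graded versions of the generalised Frobenius--Schur indicators of~\cite{NS10}. The absence of self-dual objects forces one of the resulting matrices to be monomial. This yields congruences modulo every power of $2$, and these force the Hodge structures to be trivial.

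The second step shows that the representations are bounded at every prime, and hence have finite image (Theorem~\ref{thm:finite}). By the theory of harmonic maps to buildings~\cite{GS,Kat,Eys}, unboundedness is detected by symmetric differentials. Here these are polynomials of fixed degree in arbitrarily many variables, and the fusion rules give them too many zeros.

The third step shows that a simple, non-pointed modular category has infinite braid group images (Theorem~\ref{thm:infinite}). We describe the invariant tensors in terms of \'etale algebras, using a ring analogous to the ring of components of Hurwitz spaces~\cite{EVW}. We then apply the eighth moment theorem of Guralnick and Tiep~\cite{GT}.

We use the Feit--Thompson theorem and do not reprove it. Through~\cite{GT}, the proof also depends on the classification of finite simple groups. The question of~\cite{ENO11} in even dimension is not settled here.

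Our conventions are as follows. All categories are over $\CC$ unless stated otherwise. We write $\I$ for a complete set of simple objects, $\tid$ for the unit, $X^{\vee}$ for the dual, $F$ for the Grothendieck ring, and $d$ for the Frobenius--Perron dimension. We call $\C$ \emph{odd} if $d(\C)$ is an odd integer. In that case all $d(X)$ are integers~\cite[Corollary~3.11]{GN}, and they are the categorical dimensions for a canonical spherical structure~\cite[Propositions~8.23 and~8.24]{ENO05}, which we always use. Moreover, by~\cite[Corollary~8.2]{NS07},
\begin{align}\label{eq:no-self-dual}
  X \in \I,\quad X \cong X^{\vee} \quad\implies\quad X = \tid.
\end{align}

Section~\ref{sec:blocks} recalls conformal blocks and their Hodge structures. Sections~\ref{sec:tubes} and~\ref{sec:unitary} carry out the first step, Section~\ref{sec:finite} the second, and Section~\ref{sec:infinite} the third. The main theorem and its consequences are in Section~\ref{sec:main}. Appendix~\ref{app:comm} contains the commutative algebra needed for the third step.

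\section{Preliminaries on conformal blocks}\label{sec:blocks}

Let $\C$ be a modular tensor category which is the Drinfeld centre of a spherical fusion category, so that it has no framing anomaly. A \emph{coloured surface} is a closed oriented surface with finitely many marked points, each carrying a tangent direction and a simple object. The modular functor of $\C$ assigns to each coloured surface $\Sigma$ a finite dimensional vector space $V(\Sigma)$, with the following properties~\cite{Tur,BK,AP}.
\begin{enumerate}[label=(V\arabic*)]
\item $V$ is functorial for isotopy classes of diffeomorphisms, takes disjoint unions to tensor products, and ignores points coloured by $\tid$. We have
\[ V(S^2;X_1,\dots,X_n) = \Hom(\tid, X_1 \otimes \dots \otimes X_n), \]
and braids act on this space through the braiding of $\C$.
\item If $\Sigma'$ is obtained by cutting $\Sigma$ along a circle and capping with two marked discs, then $V(\Sigma) \cong \bigoplus_{X \in \I} V(\Sigma';X,X^{\vee})$, naturally in the surface and the parametrised circle.
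\item Let $\overline{\Sigma}$ be $\Sigma$ with the opposite orientation and the dual colours. There is a natural perfect pairing between $V(\overline{\Sigma})$ and $V(\Sigma)$. It is compatible with (V2) up to a non-zero scalar on each summand.
\end{enumerate}
These spaces form local systems on moduli spaces of curves, and extend over an orbifold version of the Deligne--Mumford compactification.

\begin{DEF}
A \emph{Hodge grading} of $V$ is a decomposition $V(\Sigma) = \bigoplus_{w \in \R} V^w_j(\Sigma)$, for every coloured surface $\Sigma$ and complex structure $j$ on it, such that:
\begin{enumerate}[label=(H\arabic*)]
\item as $j$ varies, it is a polarisable complex variation of Hodge structure on the compactified moduli space (that is, a sum of such variations, one for each coset of $\Z$ in $\R$);
\item it is preserved by isomorphisms of coloured Riemann surfaces, is independent of the tangent directions, is additive under disjoint union, and ignores points coloured by $\tid$;
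\item when a circle is pinched, it converges to the grading on the right-hand side of (V2).
\end{enumerate}
The numbers $w$ with $V^w_j(\Sigma) \neq 0$ are the \emph{weights} of $V(\Sigma)$. Spheres with at most two marked points have weight $0$.
\end{DEF}

The next statement is the existence theorem of~\cite{God1}, whose semisimplicity hypothesis is shown in~\cite{God2} always to hold.

\begin{THM}[Godfard]\label{thm:godfard}
The modular functor $V$ admits a Hodge grading.
\end{THM}

In this formulation we have subtracted half of the weight of $V(S^2;X,X^{\vee})$ for each point coloured by $X$. This removes any correction term from (H3), at the price of allowing non-integer weights. Given real numbers $a_X$ with $a_{X^{\vee}} = -a_X$, we may still \emph{shift} a Hodge grading, by adding $\sum_i a_{X_i}$ to the weights of a surface with colours $X_i$. Godfard also proves uniqueness up to shifts. We recall the reason in the course of the next proof.

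\begin{LEMMA}\label{lem:mirror}
The Hodge grading can be chosen so that the pairing \textup{(V3)} identifies $V^w_{-j}(\overline{\Sigma})$ with the dual of $V^w_j(\Sigma)$, for every $w$.
\end{LEMMA}
\begin{proof}
Regard a Hodge grading as the operator $\delta$ acting by $w$ on $V^w_j$. Let $\delta'$ be the transpose of $\delta$ on $V(\overline{\Sigma})$ at $-j$. The map $j \mapsto -j$ is antiholomorphic. Both antiholomorphic pull-back and dualisation preserve variations of Hodge structure once the weights are negated. The two signs cancel, so $\delta'$ is again a Hodge grading.

Write the flat connection as $\nabla = D + \theta + \theta^*$, where $D$ preserves the grading and $\theta$ is the Higgs field. Then $\nabla\delta = \theta - \theta^*$. By the uniqueness of harmonic metrics up to flat automorphisms~\cite{Cor}, $\theta$ and $\theta^*$ depend only on the local system. So $\delta' - \delta$ is flat. By (H3), its values on spheres with three points form a derivation of the associator, i.e.\ a Davydov--Yetter $2$-cocycle. This is a coboundary~\cite[Theorem~2.27]{ENO05}, so $\delta'-\delta$ acts on $V(S^2;X,Y,Z^{\vee})$ by a scalar $b_X+b_Y-b_Z$. These scalars are real, so we may take the $b_X$ real. Spheres with two points give $b_{\tid}=0$ and $b_{X^{\vee}} = -b_X$. Cutting into pairs of pants shows that $\delta'$ is the shift of $\delta$ by $b$.

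Shifting $\delta$ by $a$ shifts $\delta'$ by $-a$. It remains to take $a = b/2$.
\end{proof}

We fix such a grading. Let $\Gamma \subset \R$ be the subgroup generated by all weights. It is finitely generated, by (H3). For an operator $g$ preserving the grading, put
\[ \tr_u(g) = \sum_w \tr\big(g \mid V^w_j(\Sigma)\big)\, u^w \in \CC[\Gamma], \qquad \dim_u V(\Sigma) = \tr_u(\mathrm{id}). \]
We also regard these as functions of a real variable $u>0$.

\section{Rotating tubes}\label{sec:tubes}

We keep the notation of the previous section.

\begin{DEF}
Let $r,r' \in \Q/\Z$. A \emph{rotating tube} from $r$ to $r'$ is a connected oriented cobordism $T$ from the circle $\R/\Z$ to itself, possibly with coloured points in its interior, together with an automorphism $g$ of finite order which rotates the incoming circle by $r$ and the outgoing circle by $r'$. Any genus is allowed.
\end{DEF}

For $I,J \in \I$, let $T_{JI}$ be the surface obtained by capping the two ends with discs whose centres are coloured by $I$ and $J^{\vee}$. Extend $g$ over the discs by rotations, and choose a $g$-invariant complex structure. The extension turns the tangent directions at the two centres. We correct this by twisting back, near the centres, through the representatives of $r$ and $r'$ in $[0,1)$. The resulting mapping class acts on $V(T_{JI})$ by an operator $g_{JI}$, which preserves the grading by (H2). Define an $\I \times \I$-matrix by
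\[ M(T)_{JI} = \tr_u(g_{JI}). \]
Let $\overline{T}$ be the rotating tube from $r'$ to $r$ obtained by reversing the orientation, exchanging the ends and dualising the colours.

\begin{LEMMA}\label{lem:tubes}
The matrix $M(T)$ does not depend on the complex structure, and the coefficients of its entries are cyclotomic integers. Furthermore:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $M(T_2 \circ T_1) = M(T_2)M(T_1)$, and a cylinder without marked points gives the identity matrix;
\item $M(\overline{T})$ is the conjugate transpose of $M(T)$, for every $u>0$.
\end{enumerate}
\end{LEMMA}
\begin{proof}
A power of the corrected mapping class is a product of Dehn twists around the two centres. These act by roots of unity, by Vafa's theorem~\cite[Theorem~3.1.19]{BK}. So $g_{JI}$ has finite order. The multiplicities of its eigenvalues on $V^w_j$ are therefore constant along any path of invariant complex structures, including a path which ends at a nodal curve. Any two invariant complex structures are joined by such a path, since invariant metrics form a convex set. This proves the first sentence.

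For (i), pinch the circle along which $T_1$ and $T_2$ are glued. An isotopy supported near this circle rotates it back to its original position, and turns $g$ into the union of the two corrected maps. So $g$ acts on the summand $V((T_2)_{KJ}) \otimes V((T_1)_{JI})$ of (V2) by $g_{KJ} \otimes g_{JI}$, and the product formula follows from (H3). For a cylinder, $V(T_{JI})$ has dimension $\delta_{IJ}$ and weight $0$, and the corrected map is isotopic to the identity.

For (ii), the surface $\overline{T}_{IJ}$ is the mirror image of $T_{JI}$. By Lemma~\ref{lem:mirror}, their spaces of weight $w$ are dual representations of a finite cyclic group, so the traces are complex conjugate.
\end{proof}

We will also pinch circles which are moved by $g$. Suppose that $g$ has order $m$ and that a circle has $m$ disjoint translates. If we pinch all of them, then $g$ permutes the summands in (V2). \emph{Only those summands in which all $m$ translates have the same colour contribute to the trace.}

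For $X \in \I$, let $\Omega_r(X)$ be the matrix of the cylinder, rotated by $r$, with one orbit of points coloured by $X$.

\begin{PROP}\label{prop:half-turn}
Suppose that $\C$ is odd. Let $r \in \Q/\Z$ have order $m = 2^s$ with $s \geq 2$. Then, for all $X \in \I$ and $k \geq 1$,
\[ \big(\Omega_r(X)^k\big)_{\tid\tid} = \big(\Omega_{r+1/2}(X)^k\big)_{\tid\tid}. \]
\end{PROP}
\begin{proof}
Write $r = a/m$, and let $b$ be the inverse of $a$ modulo $m$. Let $T$ be the branched cover of a cylinder with deck group $\langle g \rangle \cong \Z/m$, with monodromy $g^b$ around the incoming circle, and with one branch point, of monodromy $g^{m/2}$. The monodromy around the outgoing circle is $g^{b+m/2}$. As $4$ divides $m$, the number $b+m/2$ is invertible modulo $m$, with inverse $a+m/2$. Hence $T$ is a rotating tube from $r$ to $r+1/2$. Put $U = M(T)$. Sliding a coloured point from one end of the base cylinder to the other gives
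\begin{align}\label{eq:intertwine}
  U\,\Omega_r(X) = \Omega_{r+1/2}(X)\,U.
\end{align}

\emph{The matrix $U$ is unitary for every $u>0$.} The tube $\overline{T} \circ T$ covers a cylinder with two branch points. The preimage of a disc containing both of them consists of $m/2$ annuli, whose $m$ boundary circles form one orbit. Pinch these circles. In a summand that contributes to the trace, each annulus becomes a sphere with two points of the same colour. By~\eqref{eq:no-self-dual}, this colour is $\tid$. The rest of the surface is then a cylinder without marked points. So $U^*U = M(\overline{T} \circ T) = 1$, by Lemma~\ref{lem:tubes}.

\emph{The matrix $U$ is monomial.} Its entries are finite sums $\sum c_w u^w$ which are bounded on $(0,\infty)$, so they are constants. Thus $U$ is a unitary matrix of cyclotomic integers, and so are its Galois conjugates. If $c$ is a non-zero cyclotomic integer, then the average of $|\sigma(c)|^2$ over the Galois group is at least $1$, by the inequality of arithmetic and geometric means. Each row and each column of $U$ therefore has exactly one non-zero entry.

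\emph{The entry $U_{\tid\tid}$ is non-zero.} It is the trace of an operator of order dividing $m$ on the space of an unmarked surface of genus $\gamma = m/4$. Modulo a prime above $2$, it is congruent to the dimension of this space. By the Verlinde formula, this dimension is $\sum_{I \in \I} f_I^{\gamma-1}$, where
\begin{align}\label{eq:codegrees}
  f_I = d(\C)/d(I)^2.
\end{align}
The $f_I$ are odd integers~\cite[Theorem~2.11]{ENO11}, and $|\I|$ is odd by~\eqref{eq:no-self-dual}. So the dimension is odd.

It follows that $U_{\tid\tid}$ is the only non-zero entry in its row and column. The proposition now follows from~\eqref{eq:intertwine}.
\end{proof}

\section{Unitarity}\label{sec:unitary}

We now compare the fusion algebra with its deformation by the Hodge numbers. For $X \in \I$, let
\[ P^X_n(u) = \dim_u V(S^2;X,\dots,X) \in \Z[\Gamma], \]
where there are $n$ marked points.

\begin{LEMMA}\label{lem:congruence}
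Let $\C$ be an odd Drinfeld centre, and let $n \geq 2$ be a power of $2$. Then
\[ P^X_n(u) \equiv P^X_{n/2}(u^2) \pmod{n\,\Z[\Gamma]}. \]
\end{LEMMA}
\begin{proof}
Place the $n$ points symmetrically on the equator. For $r \in \frac{1}{n}\Z/\Z$, let $\chi(r)$ be the graded trace of the rotation by $r$. Each coefficient of $\chi$ is the character of a representation, so
\[ \sum_r \chi(r)\, e^{-2\pi i r} \in n\,\Z[\Gamma]. \]
If $r$ has order $m$, then the marked points form $n/m$ orbits, and $\chi(r) = (\Omega_r(X)^{n/m})_{\tid\tid}$. By Proposition~\ref{prop:half-turn}, the terms for $r$ and $r+1/2$ cancel whenever $m \geq 4$. So the sum equals $\chi(0) - \chi(1/2)$.

Clearly $\chi(0) = P^X_n(u)$. To compute $\chi(1/2)$, pinch a circle around $n/2$ consecutive points, and also its translate. The annulus between them becomes a sphere with two points, so by~\eqref{eq:no-self-dual} only the colour $\tid$ contributes. On this summand, the half-turn exchanges the factors of $W \otimes W$, where $W$ is the space of the sphere with $n/2$ points. The graded trace of the exchange is $P^X_{n/2}(u^2)$.
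\end{proof}

\begin{THM}\label{thm:unitary}
Let $\C$ be an odd modular tensor category. For all objects $W,X_1,\dots,X_n$, the pure braid group preserves a positive definite Hermitian form on $\Hom(W, X_1 \otimes \dots \otimes X_n)$.
\end{THM}
\begin{proof}
Replacing $\C$ by $\C \boxtimes \C^{\rev}$, we may assume that $\C$ is a Drinfeld centre. We show that $\Gamma = 0$. This suffices, because a polarised variation of Hodge structure with a single weight is unitary.

Let $F_u$ be the free $\Z[\Gamma]$-module on $\I$, with the product
\[ X \cdot Y = \sum_{Z \in \I} \dim_u V(S^2;X,Y,Z^{\vee})\; Z. \]
Let $t$ be the coefficient of $\tid$, and let $h = \sum_{X \in \I} X \cdot X^{\vee}$. By (H2) and (H3), $F_u$ is a commutative Frobenius algebra in which $\{X\}$ and $\{X^{\vee}\}$ are dual bases, and
\begin{align}\label{eq:frobenius}
  P^X_n(u) = t(X^n), \qquad \dim_u V(\Sigma_{\gamma}) = t(h^{\gamma}),
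\end{align}
where $\Sigma_{\gamma}$ is the unmarked surface of genus $\gamma$. At $u=1$ we recover $F$. The eigenvalues of $h$ on $F$ are the odd integers $f_I$ of~\eqref{eq:codegrees} (cf.~\cite[Section~4]{KH}). The trace of multiplication by $x$ is $t(hx)$, so the discriminant of $F$ is $\pm\prod_I f_I$, which is odd.

Fix $s \geq 1$. Let $\cO$ be the complete discrete valuation ring obtained by adjoining the $2^s$-th roots of unity to the Witt vectors of $\overline{\mathbb{F}}_2$. Let $\varepsilon$ be a homomorphism from $\Gamma$ to these roots of unity, and let $F_{\varepsilon}$ be the $\cO$-algebra obtained from $F_u$ by $u^w \mapsto \varepsilon(w)$. The algebras $F_{\varepsilon}$ and $F \otimes \cO$ have the same reduction, which is a product of copies of $\overline{\mathbb{F}}_2$. By Hensel's lemma both are products of copies of $\cO$. We label their characters $\lambda^{\varepsilon}_I$ and $\lambda_I$, for $I \in \I$, so that they have the same reductions and $\lambda_I(h) = f_I$. Put $f^{\varepsilon}_I = \lambda^{\varepsilon}_I(h)$, which is a unit. On $F_{\varepsilon}$ we have $t = \sum_I \lambda^{\varepsilon}_I/f^{\varepsilon}_I$, and similarly on $F \otimes \cO$.

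Applying Lemma~\ref{lem:congruence} $s$ times gives, for $k > s$,
\[ P^X_{2^k}(u) \equiv P^X_{2^{k-s}}\big(u^{2^s}\big) \pmod{2^{k-s}}. \]
The right-hand side has the same value at $\varepsilon$ as at $u=1$. So, by~\eqref{eq:frobenius},
\[ \sum_I \frac{\lambda^{\varepsilon}_I(X)^{2^k}}{f^{\varepsilon}_I} - \sum_I \frac{\lambda_I(X)^{2^k}}{f_I} \longrightarrow 0 \quad \text{in } \cO, \text{ as } k \to \infty. \]
Since $\lambda^{\varepsilon}_I(X)$ and $\lambda_I(X)$ have the same reduction, the difference of their $2^k$-th powers also tends to $0$. Hence
\[ \sum_I \left( \frac{1}{f^{\varepsilon}_I} - \frac{1}{f_I} \right) \lambda_I(X)^{2^k} \longrightarrow 0 \qquad \text{for all } X \in \I. \]
The matrix $\big(\lambda_I(X)^{2^k}\big)_{X,I}$ is invertible over $\cO$, because its reduction is a Frobenius twist of the reduced character table. Therefore $f^{\varepsilon}_I = f_I$ for every $I$.

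By~\eqref{eq:frobenius}, the value of $\dim_u V(\Sigma_{\gamma})$ at $\varepsilon$ is now $\sum_I f_I^{\gamma-1} = \dim V(\Sigma_{\gamma})$. A sum of $N$ roots of unity equals $N$ only if they all equal $1$. So $\varepsilon(w) = 1$ for every weight $w$ of $V(\Sigma_{\gamma})$. As $\Gamma$ is free abelian of finite rank, the homomorphisms $\varepsilon$, for varying $s$, separate its elements. Thus unmarked surfaces have only the weight $0$.

Finally, let $w$ be a weight of any $V(\Sigma)$. It is also a weight of $V(\overline{\Sigma})$. Gluing $\Sigma$ to $\overline{\Sigma}$ at all the marked points shows that $2w$ is a weight of an unmarked surface. So $w=0$.
\end{proof}

\section{Finiteness of the braid group images}\label{sec:finite}

Let $K$ be a finite extension of $\Q_p$. We use the following consequence of the work of Gromov and Schoen~\cite{GS}. See~\cite{Kat} and~\cite[Section~3]{Eys}, and also~\cite[Theorems~A--C]{DM}.

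\begin{THM}\label{thm:harmonic}
To every isomorphism class of semisimple $K$-local systems $\cV$ on a smooth complex projective variety $S$, one can attach symmetric differentials $s_k(\cV) \in H^0(S,\Sym^k\Omega^1_S)$, for $k \geq 1$, such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $s_k$ is additive on direct sums;
\item $s_k$ commutes with pull-back along morphisms of smooth projective varieties;
\item if $s_k(\cV) = 0$ for all $k$, then $\cV$ has bounded monodromy.
\end{enumerate}
\end{THM}

\begin{REM}
The local system carries a pluriharmonic family of $K$-norms. On a dense open set this has local flat orthogonal bases $v_i$, and $s_k = \sum_i (\partial \log\|v_i\|)^k$. Property (ii) holds even for maps into the complement of this open set. Indeed, for any local flat basis the functions $\ell_i = \log\|v_1 \wedge \dots \wedge v_i\|$ are Lipschitz and plurisubharmonic, and $s_k = \sum_i(\partial\ell_i - \partial\ell_{i-1})^k$ almost everywhere. This formula passes to limits of holomorphic discs, because uniform convergence of subharmonic functions implies local $L^1$ convergence of their gradients.
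\end{REM}

The construction extends to a semisimple local system on a smooth quasi-projective variety whose local monodromies, along a normal crossings boundary, have finite order. By Selberg's lemma, there is a finite \'etale Galois cover on which the monodromy group is torsion-free. The local system extends over a smooth compactification of this cover. By (ii), its differentials descend to the original variety, do not depend on the choices, and again satisfy (i)--(iii).

Let $\C$ be an odd modular tensor category. It has a split form over a number field $E$~\cite[Theorem~2.31 and Remark~2.33]{ENO05}. Let $K$ be the completion of $E$ at a finite place. Fix $k \geq 1$ and objects $W$ and $Y$. For objects $X_1,\dots,X_n$, let $\cV(X_1,\dots,X_n)$ be the $K$-local system with fibre
\[ \Hom(W, Y \otimes X_1 \otimes \dots \otimes X_n) \]
on the space of distinct points $(z,x_1,\dots,x_n)$ of $\CC$. By Theorem~\ref{thm:unitary}, every subgroup of its monodromy group acts semisimply. Its local monodromies are products of commuting ribbon twists, so they have finite order. Let $f(X_1,\dots,X_n)$ be the coefficient of $dz^k$ in $s_k(\cV(X_1,\dots,X_n))$.

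\begin{LEMMA}\label{lem:polynomial}
The function $f(X_1,\dots,X_n)$ is a homogeneous polynomial of degree $k$ in the variables $y_i = 1/(x_i - z)$. It is additive in each $X_i$, and invariant under simultaneous permutations of the $X_i$ and the $y_i$. Moreover,
\begin{align}
  f(X_1,\dots,X_n,\tid) &= f(X_1,\dots,X_n), \label{eq:unit}\\
  f(X_1,X_2,X_3,\dots,X_n)\big|_{y_1=y_2} &= f(X_1 \otimes X_2,X_3,\dots,X_n). \label{eq:fuse}
\end{align}
\end{LEMMA}
\begin{proof}
Additivity, symmetry and~\eqref{eq:unit} follow from (i) and (ii).

In the coordinates $(z,y_1,\dots,y_n)$, the configuration space is the complement in $\CC^{n+1}$ of the hyperplanes $y_i=y_j$ and $y_i=0$. These correspond to the divisors $x_i=x_j$ and $x_i=\infty$. Let $S \to (\mathbb{P}^1)^{n+1}$ be a compactified cover over which the local system extends. Above a general point of one of these divisors, $S$ is obtained by extracting a root of $x_i-x_j$ or of $1/x_i$. The vector field $\partial/\partial z$, taken with all $x_i$ fixed, therefore lifts to a holomorphic vector field tangent to the preimage of the divisor. So $f$ has no pole along any of the hyperplanes, and is a polynomial in $z,y_1,\dots,y_n$.

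The affine group of $\CC$ is connected, so it preserves the isomorphism class of the local system, and hence preserves $s_k$. Translations show that the polynomial does not involve $z$. Dilations show that it is homogeneous of degree $k$.

For~\eqref{eq:fuse}, take a general line in the divisor $x_1=x_2$ on which only $z$ varies, and a curve in $S$ above it. On a subgroup of finite index, the monodromy along this curve is obtained by moving $z$ while $x_1$ and $x_2$ stay fixed and close together. By the hexagon axiom, this is the monodromy of $\cV(X_1 \otimes X_2,X_3,\dots,X_n)$ along the line. Now apply (ii).
\end{proof}

\begin{THM}\label{thm:finite}
The braid group representations of an odd modular tensor category have finite image.
\end{THM}
\begin{proof}
We first show that $f$ vanishes. Extend it multilinearly to the semisimple algebra $F \otimes \CC$, and let $e_1,\dots,e_n$ be primitive idempotents.

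Suppose that $e_a \neq e_1$ for some $a$. Replace the argument $e_1$ by $k+1$ copies of itself. As $e_1e_a=0$, equation~\eqref{eq:fuse} shows that the resulting polynomial is divisible by $k+1$ distinct linear forms. It has degree $k$, so it is zero. Setting the $k+1$ variables equal gives $f(e_1,\dots,e_n)=0$.

The unit is the sum of the primitive idempotents. So for a primitive idempotent $e$ we obtain
\[ f(e,e,\dots,e) = f(e,\tid,\dots,\tid) = f(e)(y_1). \]
For $n=2$, symmetry gives $f(e)(y_1) = f(e)(y_2)$. Thus $f(e)$ is constant, and it is zero because $k \geq 1$. This proves that $f=0$.

By Theorem~\ref{thm:harmonic}(iii), applied to a line on which only $z$ varies, the subgroup of the pure braid group which moves one chosen point has bounded image over $K$. These subgroups are normal and generate the pure braid group, so it is their product. Its image is therefore bounded at every finite place of $E$.

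Every Galois conjugate of $\C$ is again odd. By Theorem~\ref{thm:unitary}, the image is also bounded at every infinite place. The group is finitely generated, so its matrix entries are integral outside a finite set of places. They therefore lie in a bounded subset of a fractional ideal of $E$, which is a finite set.
\end{proof}

\section{Invariant tensors and \'etale algebras}\label{sec:infinite}

In this section $\C$ is a simple, non-pointed modular tensor category, of any dimension. In particular, $\tid$ is its only invertible object. We will show that its braid group representations have too few invariants to have finite image, using the following result.

\begin{THM}[{Guralnick--Tiep~\cite[Theorem~1.4]{GT}}]\label{thm:GT}
Let $U$ be a complex vector space of dimension at least $7$, let $\mathcal{G}$ be $\mathrm{GL}(U)$, $\mathrm{O}(U)$ or $\mathrm{Sp}(U)$, and let $G$ be a finite subgroup of $\mathcal{G}$. Then $G$ has more invariants than $\mathcal{G}$ on $U^{\otimes 4} \otimes (U^*)^{\otimes 4}$.
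\end{THM}

We recall some terminology from~\cite{DMNO}. An algebra $A$ in a braided fusion category is \emph{\'etale} if it is commutative and separable, and \emph{connected} if $\Hom(\tid,A)=\CC$. There are finitely many connected \'etale algebras up to isomorphism. An $A$-module is \emph{local} if the action is unchanged by the double braiding. The free module $A \otimes Y$ is local if and only if $Y$ centralises $A$.

Let $\C_1$ and $\C_2$ be modular, and let $\phi \colon \C_1^{\rev} \to \C_2$ be a braided equivalence. Then $\bigoplus_Z Z \boxtimes \phi(Z)^{\vee}$, summed over simple $Z$, is a connected \'etale algebra, which we call \emph{diagonal}. It is Lagrangian, i.e.\ each of its local modules is a direct sum of copies of the algebra.

\begin{LEMMA}\label{lem:goursat}
Let $\C_1,\dots,\C_m$ be simple, non-pointed modular categories. Let $A$ be a connected \'etale algebra in $\C_1 \boxtimes \dots \boxtimes \C_m$ with $A \cap \C_i = \tid$ for every $i$. Then $A$ is a product of diagonal algebras $A_{ij} \in \C_i \boxtimes \C_j$, over a set of disjoint pairs $\{i,j\}$.
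\end{LEMMA}
\begin{proof}
Put $\D = \C_2 \boxtimes \dots \boxtimes \C_m$. By induction, $A' = A \cap \D$ has the stated form. Its category of local modules is the product $\D_0$ of the unpaired factors. By~\cite[Theorem~3.6]{DNO}, $A$ is obtained from $A'$ by means of a braid-reversing equivalence between a fusion subcategory of $\C_1$ and a fusion subcategory $\D_1 \subseteq \D_0$. If these are trivial, then $A=A'$.

Otherwise $\D_1 \simeq \C_1^{\rev}$ is simple. Take a non-trivial simple object $Z$ of $\D_1$, and a factor $\C_j$ in which its component $Z_j$ is non-trivial. Then $Z \otimes Z^{\vee}$ contains $Z_j \otimes Z_j^{\vee} \neq \tid$. So $\D_1$ meets $\C_j$ non-trivially, and $\D_1 = \C_j$. Hence $A = A_{1j} \boxtimes A'$.
\end{proof}

Fix a simple object $Y \neq \tid$ of $\C$, and let $V_n = \Hom(\tid,Y^{\otimes n})$, a representation of the braid group $B_n$. The object $Y^{\vee}$ of $\C^{\rev}$ gives the dual representation. Let $(\C_i,Y_i)$ be $(\C,Y)$ for $1 \leq i \leq 4$, and $(\C^{\rev},Y^{\vee})$ for $5 \leq i \leq 8$. Put
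\[ \A = \C_1 \boxtimes \dots \boxtimes \C_8, \qquad X = Y_1 \boxtimes \dots \boxtimes Y_8. \]
Let $S = \bigoplus_n S_n$ be the free commutative algebra on $X$, so that $S_n$ is the largest quotient of $X^{\otimes n}$ on which $B_n$ acts trivially. Let $R = \Hom(\tid,S)$. Linear forms on $R_n$ are the same as $B_n$-invariant linear forms on $V_n^{\otimes 4} \otimes (V_n^*)^{\otimes 4}$.

By Proposition~\ref{prop:nullstellensatz}, $R$ is finitely generated and $S$ is finite over $R$. For a maximal ideal $\fm$ of $R$, let $A_{\fm}$ be the quotient of $S/\fm S$ by its largest nilpotent ideal. It is a connected \'etale algebra, by Theorem~\ref{thm:CST}. We call $\fm$ \emph{paired} if $A_{\fm}$ is a product of four diagonal algebras. In that case $X$ occurs exactly once in $A_{\fm}$. Writing $\iota \colon X \to A_{\fm}$ for the natural map, we let
\[ \pi_{\fm} \colon S \to A_{\fm}[t] \]
be the homomorphism extending $\iota\, t$. The linear form which $\pi_{\fm}$ induces on $R_n$ is a product of four $B_n$-invariant bilinear forms. Let $J$ be the intersection of the kernels of all the $\pi_{\fm}$.

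\begin{LEMMA}\label{lem:ideals}
There are integers $m,e \geq 1$ and non-zero subobjects $Y_i' \subseteq Y_i^{\otimes m}$ with the following property. Let $I_i \subseteq S$ be the ideal generated by the image in $S_m$ of $Y_i' \boxtimes \big(\boxtimes_{j \neq i} Y_j^{\otimes m}\big)$, and let $I = I_1 \cdots I_8$. Then $I^e \cap J = 0$.
\end{LEMMA}
\begin{proof}
\emph{The ideal $J$ vanishes near paired points.} Let $\fm$ be paired, let $l \geq 1$, and put $T = S/\fm^l S$. The kernel of $T \to A_{\fm}$ is nilpotent. As $A_{\fm}$ is separable, its Hochschild $2$-cocycles are coboundaries, so this map has an algebra section. The section makes the commutative algebra $T$ a local $A_{\fm}$-module. Since $A_{\fm}$ is Lagrangian, multiplication gives an isomorphism of algebras $A_{\fm} \otimes \Hom(\tid,T) \cong T$. As $X$ occurs once in $A_{\fm}$, the map $X \to T$ has the form $\iota \otimes t_0$. Thus $S \to T$ factors through $\pi_{\fm}$, and $J \subseteq \fm^l S$.

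By Krull's intersection theorem, the localisation $J_{\fm}$ is zero. So the annihilator $\fa \subseteq R$ of $J$ is contained in no paired maximal ideal. By the Artin--Rees lemma, $\fa^c S \cap J = 0$ for some $c$.

\emph{The choice of $Y_i'$.} Let $A \neq \tid$ be a connected \'etale algebra in $\C_i$. Its centraliser is a proper fusion subcategory, and hence is trivial. So the largest local summand $L$ of $A \otimes Y_i$ is a proper summand, and $\rho = d(L)/d(A) < d(Y)$. The target of the natural map
\begin{align}\label{eq:local-part}
  Y_i^{\otimes m} \to L \otimes_A \dots \otimes_A L
\end{align}
has dimension $d(A)\rho^m$. There are finitely many $A$, so for large $m$ the maps~\eqref{eq:local-part} have a non-zero common kernel. We take this to be $Y_i'$.

\emph{The ideal $I$ vanishes at unpaired points.} Let $\fm$ be unpaired. By Lemma~\ref{lem:goursat}, either $X$ maps to zero in $A_{\fm}$, or $A = A_{\fm} \cap \C_i \neq \tid$ for some $i$. In the first case $I$ maps to zero. In the second case $A_{\fm}$ is a local $A$-module, so the multiplication $X^{\otimes m} \to A_{\fm}$ factors through~\eqref{eq:local-part} in the $i$-th factor. Then $I_i$ maps to zero, and so does $I$.

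It follows that $\Hom(\tid,I)$ lies in every maximal ideal containing $\fa$. Its elements are therefore nilpotent modulo $\fa^c$. By Proposition~\ref{prop:nullstellensatz}(i), applied to $S/\fa^c S$, we have $I^e \subseteq \fa^c S$ for some $e$.
\end{proof}

\begin{THM}\label{thm:infinite}
Let $\C$ be a simple, non-pointed modular tensor category, and let $Y \neq \tid$ be a simple object. Then $B_n$ has infinite image on $V_n = \Hom(\tid,Y^{\otimes n})$ for some $n$.
\end{THM}
\begin{proof}
Suppose that all the images are finite. By the Perron--Frobenius theorem, $\dim V_n/d(Y)^n$ is bounded below by a positive constant for an infinite set of $n$. We only consider these $n$. Proposition~\ref{prop:nullstellensatz}(ii), applied to $Y \boxtimes Y^{\vee} \in \C \boxtimes \C^{\rev}$, shows that $\dim \End_{B_n}(V_n)$ is bounded by a polynomial in $n$. Hence $V_n$ has an irreducible summand $U$ with
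\begin{align}\label{eq:large}
  \dim U \geq d(Y)^n/q(n),
\end{align}
for a fixed polynomial $q$. Let $U_i \subseteq \Hom(\tid,Y_i^{\otimes n})$ be a copy of $U$ for $i \leq 4$, and a copy of $U^*$ for $i \geq 5$.

Let $\phi$ be an invariant linear form on $\bigotimes_i U_i$, and extend it to a linear form on $R_n$. By Lemma~\ref{lem:ideals}, we can write $\phi = \phi_1 + \phi_2$, where $\phi_1$ vanishes on $J$ and $\phi_2$ vanishes on $I^e$. The form $\phi_1$ is a linear combination of the forms induced by the $\pi_{\fm}$. We claim that, for large $n$, the form $\phi_2$ vanishes on $\bigotimes_i U_i$.

Write $Y_i^{\otimes m} = Y_i' \oplus Y_i''$, and group the strands into $b = \lfloor n/m \rfloor$ blocks of length $m$ and a remainder. This decomposes $\Hom(\tid,Y_i^{\otimes n})$ into $2^b$ summands. Let $H_i$ be the sum of those in which at least $8e$ blocks equal $Y_i'$. Given one such summand for each $i$, we can choose $e$ of these blocks for each $i$ so that all $8e$ positions are distinct. So $\bigotimes_i H_i$ maps into $I^e$, and $\phi_2$ vanishes on it.

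The codimension of $H_i$ is at most a polynomial in $n$ times $\max(1,d(Y_i''))^b$, and $d(Y_i'') < d(Y)^m$. By~\eqref{eq:large}, for large $n$ the codimension $c_i$ of $U_i \cap H_i$ in $U_i$ is less than $\frac{1}{8}\dim U$. Choose invariant inner products, and let $\Pi_i$ be the orthogonal projection of $U_i$ onto $U_i \cap H_i$. The restriction of $\phi_2$ is the inner product with an invariant vector $v \in \bigotimes_i U_i$, and $(\bigotimes_i \Pi_i)v = 0$. By Schur's lemma, an operator $a$ acting on one factor satisfies $\langle v,av \rangle = \|v\|^2 \tr(a)/\dim U$. Hence
\[ \|v\|^2 \leq \sum_{i=1}^8 \langle v,(1-\Pi_i)v \rangle = \|v\|^2 \sum_{i=1}^8 \frac{c_i}{\dim U}. \]
This forces $v=0$, and proves the claim.

So every invariant form on $U^{\otimes 4} \otimes (U^*)^{\otimes 4}$ is a linear combination of products of invariant bilinear forms. If $U \not\cong U^*$, let $\mathcal{G} = \mathrm{GL}(U)$. Otherwise, let $\mathcal{G}$ be the orthogonal or symplectic group of the invariant bilinear form on $U$. By Schur's lemma, all these products are invariant under $\mathcal{G}$. As $\dim U \geq 7$ for large $n$, this contradicts Theorem~\ref{thm:GT}.
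\end{proof}

\section{The odd order theorem}\label{sec:main}

By~\cite[Proposition~4.5]{ENO11}, solvable fusion categories are closed under Deligne products, fusion subcategories and Morita equivalence, and under extensions and equivariantisations by solvable groups. Pointed braided categories are solvable.

\begin{THM}\label{thm:main}
Every fusion category over $\CC$ whose Frobenius--Perron dimension is an odd integer is solvable.
\end{THM}
\begin{proof}
We first treat an odd modular category $\C$, by induction on $d(\C)$. If $\C$ is simple, then it is pointed, by Theorems~\ref{thm:finite} and~\ref{thm:infinite}. Otherwise, let $\D$ be a non-trivial proper fusion subcategory.

If $\D$ is modular, then $\C \simeq \D \boxtimes \D'$, where $\D'$ is the centraliser~\cite[Theorem~4.2]{Mue}. Both factors are odd and modular, so $\C$ is solvable by induction.

If $\D$ is not modular, then $\D \cap \D'$ is a non-trivial symmetric category of odd dimension. It is therefore $\Rep(G)$ for a group $G$ of odd order~\cite[Corollary~2.50]{DGNO}, and $G$ is solvable by~\cite{FT}. By~\cite[Proposition~4.56]{DGNO}, $\C$ is a $G$-equivariantisation of a $G$-extension of a modular category of dimension $d(\C)/|G|^2$. So $\C$ is again solvable by induction.

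Now let $\C$ be any odd fusion category. Its Drinfeld centre is modular of dimension $d(\C)^2$, and hence solvable. The centre is Morita equivalent to $\C \boxtimes \C^{\mathrm{op}}$, which contains $\C$. So $\C$ is solvable.
\end{proof}

We return to the setting of the introduction. Recall that \emph{gauging} a group $G$ in a modular category means forming a $G$-crossed braided extension and then equivariantising.

\begin{COR}\label{cor:modular}
Let $\C \neq \Vect$ be a modular tensor category whose charge-conjugation invariant has trace one. Then $\C$ has a non-trivial simple current. As a braided category, it is obtained from a pointed modular category by successively gauging cyclic groups of odd prime order.
\end{COR}
\begin{proof}
The category $\C$ is odd, by~\cite[Theorem~2.2]{HR} and~\cite[Corollary~8.2]{NS07}. A non-trivial solvable category has a non-trivial invertible object~\cite[Proposition~4.5]{ENO11}, which gives the first statement.

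If $\C$ has no non-trivial symmetric subcategory, then it is a product of simple modular categories, as in the proof above, so it is pointed. Otherwise it contains $\Rep(G)$ with $G$ non-trivial and solvable, and hence contains $\Rep(\Z/p)$ for an odd prime $p$. It is then obtained by gauging $\Z/p$ in a smaller odd modular category, and we conclude by induction.
\end{proof}

\begin{COR}
Every odd fusion category admits a unitary structure, and every odd braided fusion category has finite braid group images. Every complex semisimple Hopf algebra of odd dimension greater than one has a non-trivial group-like element and a non-trivial one-dimensional representation.
\end{COR}
\begin{proof}
Solvable categories are weakly group-theoretical. Such categories are unitary by~\cite{GHR}, and the braided ones have finite braid group images by~\cite[Theorem~7.2]{GrN}. For a Hopf algebra $H$ as in the statement, both $\Rep(H^*)$ and $\Rep(H)$ are solvable, so each has a non-trivial invertible object.
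\end{proof}

\begin{REM}
The property F conjecture~\cite{NR} predicts that a braided fusion category has finite braid group images exactly when its dimension is an integer. For modular categories, the implication from finiteness to integrality was recently proved in~\cite{LR,ABCPT}. The corollary gives the opposite implication in odd dimension. In even dimension our argument stops at Proposition~\ref{prop:half-turn}, since non-trivial self-dual objects then contribute to $U^*U$.
\end{REM}

\appendix

\section{Commutative algebras in a braided fusion category}\label{app:comm}

Let $\A$ be a braided fusion category. In this appendix an \emph{algebra} is a commutative algebra $S$ whose underlying object is a possibly infinite direct sum of simple objects of $\A$. Its right submodules are two-sided ideals. An ideal is \emph{finitely generated} if it is generated by a subobject of finite length. We call $S \neq 0$ a \emph{domain} if the product of any two non-zero ideals is non-zero. For algebras of finite length we have the following result, valid over any algebraically closed field of characteristic zero.

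\begin{THM}[{\cite{CST}; see also \cite[Proposition~2.7]{DMNO}}]\label{thm:CST}
An algebra of finite length in a fusion category which has no non-zero nilpotent ideal is separable, and is a finite product of algebras without non-zero proper ideals.
\end{THM}

The next proof adapts Martindale's construction of the extended centroid~\cite{Mar}.

\begin{LEMMA}\label{lem:domain}
Let $S$ be a domain and let $I \neq 0$ be an ideal. Then $\Hom(\tid,I) \neq 0$.
\end{LEMMA}
\begin{proof}
Let $\Phi = \varinjlim_J \Hom_S(J,S)$, where $J$ runs over the non-zero ideals. A non-zero module map $\phi \colon J \to S$ is injective, since $\phi(J) \cdot \ker\phi = 0$. It is then invertible in $\Phi$. On the product of the domains of $\phi$ and $\psi$, both composites are induced by $\phi \otimes \psi$. So $\Phi$ is a field.

A subobject of $\Phi \otimes_{\CC} S$ of finite length acts on every sufficiently small non-zero ideal of $S$, with values in $S$. Those which act by zero on some non-zero ideal sum to an ideal of $\Phi \otimes_{\CC} S$. Let $Q$ be the quotient. It contains $S$. By construction, a non-zero subobject $Y \subseteq Q$ of finite length satisfies $YJ \neq 0$ for every non-zero ideal $J$ of $S$, and $YJ \subseteq S$ for some such $J$.

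We claim that, for all $Y,Y' \in \A$, the multiplication map
\begin{align}\label{eq:injective}
  \Hom(Y,Q) \otimes_{\Phi} \Hom(Y',Q) \to \Hom(Y \otimes Y',Q)
\end{align}
is injective. If not, take a relation $\sum_{i=1}^m f_ig_i = 0$ with the $f_i$ linearly independent, with $(g_i) \neq 0$, and with $m$ minimal over all $Y'$. Let $L \subseteq S^{\oplus m}$ be the sum of the images of all tuples $(g_i)$ which satisfy this relation and take values in $S$. It is a non-zero submodule. By minimality, the first projection maps $L$ isomorphically onto an ideal $J$. The other projections define elements $\phi_2,\dots,\phi_m \in \Phi$, and the image of $f_1 + \sum_{i \geq 2}\phi_if_i$ annihilates $J$. So this sum is zero, a contradiction.

Suppose that $\Hom(Y,Q)$ contains $m$ elements which are independent over $\Phi$. By~\eqref{eq:injective}, their $n$-fold products span a copy of $(\CC^m)^{\otimes n}$ in $\Hom(Y^{\otimes n},Q)$. As $Q$ is commutative, $B_n$ acts on it by permuting the factors. By Schur--Weyl duality, these permutations span a space whose dimension is at least $m^{2n}$ divided by a polynomial in $n$. This dimension is at most $\dim\End(Y^{\otimes n}) \leq d(Y)^{2n}$. Hence $m \leq d(Y)$.

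Thus $\overline{\Phi} \otimes_{\Phi} Q$ is an algebra of finite length in the fusion category $\A \otimes \overline{\Phi}$. It is a domain by~\eqref{eq:injective}, so by Theorem~\ref{thm:CST} it has no non-zero proper ideal. The image of $\overline{\Phi} \otimes_{\CC} I$ is a non-zero ideal, and so contains the unit. Therefore $\tid$ occurs in $I$.
\end{proof}

\begin{PROP}\label{prop:nullstellensatz}
Let $S$ be an algebra and let $R = \Hom(\tid,S)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $I$ is a finitely generated ideal and every element of $\Hom(\tid,I)$ is nilpotent, then $I$ is nilpotent.
\item If $S$ is the free commutative algebra on an object $X \in \A$, then $R$ is a finitely generated $\CC$-algebra, and $\Hom(Y,S)$ is a finitely generated $R$-module for every $Y \in \A$. In particular, $\dim R_n$ is bounded by a polynomial in $n$.
\end{enumerate}
\end{PROP}
\begin{proof}
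For (i), suppose that $I$ is not nilpotent. Its powers are finitely generated, so Zorn's lemma gives an ideal $P$ which is maximal among those containing no power of $I$. Then $S/P$ is a domain in which the image of $I$ is non-zero. By Lemma~\ref{lem:domain}, there is a non-zero map from $\tid$ to this image. By semisimplicity it lifts to $I$, so it is nilpotent. This is impossible in a domain.

For (ii), let $R_+$ be the part of $R$ of positive degree. Applying (i) to the ideal generated by $X$ in $S/R_+S$ gives $S_N \subseteq R_+S$ for some $N$. Then
\[ S_n = S_N S_{n-N} = \sum_{j=1}^N R_j S_{n-j} \qquad \text{for all } n \geq N. \]
So $S_0 \oplus \dots \oplus S_{N-1}$ generates $S$ as a module over the finitely generated ring $\CC[R_1,\dots,R_N]$. Both statements follow.
\end{proof}

\end{document}
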